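\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}

\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Chow}{\mathrm{Chow}^{\mathrm{eff}}}
\newcommand{\one}{{\mathbf 1}}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{Th}{Theorem}
\newtheorem{pr}{Proposition}[section]
\newtheorem{lm}[pr]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}[pr]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Non-archimedean contractibility of Hilbert schemes}
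\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hilbert schemes, Berkovich spaces, weight complexes, differential operators.}

\subjclass[2020]{Primary 14C05, 14G22; Secondary 14C15, 14L30.}

\begin{abstract}
We prove that the Berkovich space of every nonempty Hilbert scheme of projective space is contractible, over any complete non-archimedean field, and that in characteristic zero its reduced integral weight complex is divisible by the Lefschetz motive. This extends Hartshorne's connectedness theorem to all degrees. The proof, which also covers nested Quot schemes, shrinks the Hilbert scheme to the lexicographic point by a sequence of additive group actions defined by differential operators.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Higher connectedness.}\label{int.conn}
Let $X=\Hilb^P(\bP^n_k)$ be the Hilbert scheme of closed subschemes of projective space over a field $k$ with Hilbert polynomial $P$, and assume that $X$ is nonempty. Hartshorne proved in \cite{h} that $X$ is connected. Other proofs and refinements were found by Reeves, Pardue, Mall, and Peeva and Stillman (\cite{re}, \cite{pa}, \cite{m}, \cite{ps}). In most other respects Hilbert schemes are very complicated. Every singularity type of finite type over $\bZ$ occurs on them (\cite{v}). Some of their components dominate moduli spaces of curves of large genus and, therefore, are not rationally connected (\cite{hm}). One may ask whether Hartshorne's theorem is an isolated fact or the degree zero part of a statement which holds in all degrees.

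For $k=\bC$, the space $X(\bC)$ has nonzero second cohomology as soon as $\dim X>0$, so it is not the right place to look. If $k$ is complete with respect to a non-archimedean absolute value\footnote{The trivial absolute value is allowed. Thus $k$ can be any field.}, there is a better candidate, the Berkovich space $X^{\an}$ (\cite{b1}). It has the homotopy type of a finite simplicial complex (\cite{hl}), and it is connected if and only if $X$ is. For example, if the absolute value is trivial, the Berkovich space of a projective simple normal crossing variety is homotopy equivalent to its dual complex. In general this homotopy type depends both on the way the components meet and on the singularities of each component. Our main result (Theorem \ref{th.contr}) determines it for all Hilbert schemes:
\begin{equation}\label{int.main}
\Hilb^P(\bP^n_k)^{\an}\ \text{ is contractible.}
\end{equation}
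There is no restriction on $n$, on $P$, or on the characteristic of $k$ or of its residue field. The same is true for the scheme of homogeneous ideals with a given Hilbert function, for Quot schemes of direct sums of line bundles on $\bP^n$, and for the schemes of flags of such objects.

Contractibility of the Berkovich space was proved for smooth projective rationally connected varieties over $\bC((t))$ by Brown and Foster (\cite{bf}), who built on the work of de Fernex, Koll\'ar and Xu (\cite{dfkx}). These results rest on the minimal model program and, in view of the examples above, do not apply to Hilbert schemes, even one component at a time.

\subsection{Differential operators.}\label{int.diff}
The proofs of connectedness cited above degenerate an ideal to a Borel-fixed one, and then join the latter to the lexicographic ideal by curves which are chosen separately for each ideal. To control higher homotopy groups one has to move all ideals at once. Actions of the additive group $\bG_a$ are suitable for this. The idea of comparing a proper scheme with the fixed locus of a unipotent group goes back to Fogarty and Horrocks (\cite{f}, \cite{ho}); Fogarty used it to prove that punctual Hilbert schemes are connected. However, the fixed locus of the unipotent triangular subgroup of $GL_{n+1}$ on $X$ is in general large and reducible.

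Our observation is that this fixed locus has symmetries which do not come from $\bP^n$. Let $\phi$ be a differential operator on $S=k[x_0,\dots,x_n]$ that preserves the grading. For an ideal $I$, the subspace $(1+t\phi)I$ is usually not an ideal. The failure is measured by the commutators $[\phi,x_j]$, which have smaller order. Hence $1+t\phi$ has a chance to act on the locus of ideals which are already stable under enough operators of smaller order, and then one can pass to the fixed locus again. In Theorem \ref{th.chain} we show that the operators can be arranged so as to produce a chain of closed subschemes
\begin{equation}\label{int.chain}
X=X_0\supset X_1\supset\dots\supset X_c,\qquad X_{j+1}=X_j^{\bG_a},
\end{equation}
with a new action of $\bG_a$ at each step, in which $X_c$ has only one point, the lexicographic one. The proof uses neither Hartshorne's theorem nor the combinatorics of Borel-fixed ideals. We deduce (\ref{int.main}) from (\ref{int.chain}) using the homotopy that Berkovich attached to a group action and the finiteness theorem of Hrushovski and Loeser.

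\subsection{Integral weight filtration.}\label{int.weight}
For $k=\bC$ with the trivial absolute value, $H^m(X^{\an},\bQ)$ is the weight zero part of $H^m(X(\bC),\bQ)$ (\cite{b2}). The chain (\ref{int.chain}) gives more than the vanishing of this part. Gillet and Soul\'e (\cite{gs}) associated with every variety in characteristic $0$ a complex of effective Chow motives with integral coefficients, its {\it weight complex}; Bondarko (\cite{bo}) later derived their construction from a weight structure on the category of Voevodsky motives. Through this complex, any additive invariant of Chow motives acquires a derived version for singular varieties. In Theorem \ref{th.weight} we prove that the weight complex of the Hilbert scheme has the form
$$W(X)\simeq \one\oplus (\bL\otimes C),$$
where $\bL$ is the Lefschetz motive. Thus the derived versions of birational invariants, such as holomorphic forms or the Brauer group, take the same value on $X$ as on a point. In Theorem \ref{th.coh} we conclude that the integral cohomology of $X(\bC)$ in positive degrees has no part of weight $0$ or $1$, that the Du Bois complex of $X$ has no higher cohomology, and that in characteristic $p$ the Frobenius acts nilpotently on $H^m(X,\cO_X)$ for $m>0$.

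\section{Additive group actions on Quot schemes.}\label{s.act}

\subsection{Generalities.}\label{s.gen}
Let $k$ be a field, $S=k[x_0,\dots,x_n]$ with the standard grading, and let
$$F=Se_1\oplus\dots\oplus Se_r,\qquad \deg e_1\leq\dots\leq\deg e_r,$$
be a graded free module. Fix a finite partially ordered set $\Lambda$, an integer $d_1$, and functions $h_\lambda:\bZ\to\bN$, $\lambda\in\Lambda$, which vanish for $d>d_1$. To a commutative $k$-algebra $R$ we assign the set of families $N=(N_\lambda)_{\lambda\in\Lambda}$ of graded $S\otimes R$-submodules of $F\otimes R$ such that $(F\otimes R/N_\lambda)_d$ is a locally free $R$-module of rank $h_\lambda(d)$ for all $d$, and $N_\lambda\subset N_\mu$ for $\lambda\leq\mu$. This functor is represented by a closed subscheme $X$ of a finite product of Grassmannians. We refer to any such $X$ as a {\it graded Quot scheme}. Note that every $N_\lambda$ contains $F_{>d_1}\otimes R$.

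All the schemes mentioned in \S\ref{int.conn} are of this form. Let $P$ be a polynomial and $0\ll d_0\ll d_1$. Then the Quot scheme of quotients of the sheaf $\widetilde F$ on $\bP^n$ with Hilbert polynomial $P$ is isomorphic to the graded Quot scheme defined by the single function
$$h(d)=\dim F_d\quad (d<d_0),\qquad h(d)=P(d)\quad (d_0\leq d\leq d_1),\qquad h(d)=0\quad (d>d_1);$$
in degrees $d_0\leq d\leq d_1$ the submodule consists of the sections of the twists of the kernel (\cite{ck}, Th. 1.4.1; see \cite{g} for $F=S$, which is the case of $\Hilb^P(\bP^n)$). Choosing the same $d_0,d_1$ for finitely many polynomials, we get the nested Hilbert and Quot schemes. Likewise, the scheme of homogeneous ideals with an arbitrary Hilbert function $h$ does not change if the values $h(d)$ for $d>d_1$ are replaced by $0$, provided that $d_1\gg0$ (\cite{hs}, \S 3).

By an {\it operator} we mean a $k$-linear endomorphism of $F$, extended $R$-linearly to $F\otimes R$. For a set $\Sigma$ of homogeneous operators we denote by $X_\Sigma\subset X$ the closed subscheme defined by the conditions
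$$uN_\lambda\subset N_\lambda,\qquad u\in\Sigma,\ \lambda\in\Lambda.$$
Conversely, for a closed subscheme $Y\subset X$, let $A(Y)$ be the set of operators $u$ such that $uN_\lambda\subset N_\lambda$ for every $R$, every $N\in Y(R)$ and every $\lambda$. This is a $k$-algebra containing $S$, and $\Sigma\subset A(X_\Sigma)$. An operator whose image lies in $F_{>d_1}$ belongs to $A(X)$.

If $\bG_a$ acts on a projective $k$-scheme $Y$, the fixed subscheme $Y^{\bG_a}$ is the closed subscheme whose $R$-points are the $y\in Y(R)$ with $t\cdot y=y$ in $Y(R[t])$. We say that $Y$ {\it shrinks} to a closed subscheme $Y'$ if there are closed subschemes $Y=Y_0\supset Y_1\supset\dots\supset Y_c=Y'$ and, for each $j<c$, an action of $\bG_a$ on $Y_j$ with $Y_j^{\bG_a}=Y_{j+1}$.

\subsection{The action defined by an operator.}\label{s.one}
We write $[u,v]=uv-vu$.

\begin{lm}\label{lm.act}
Let $Y=X_\Sigma$ and let $\phi$ be an operator of degree $0$ which is nilpotent on each $F_d$. Assume that
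\begin{enumerate}[(i)]
\item $\phi^m\in A(Y)$ for all $m\geq2$;
\item $\phi^m[u,\phi]\in A(Y)$ for all $m\geq0$ and all $u\in\Sigma\cup\{x_0,\dots,x_n\}$.
\end{enumerate}
Then the formula $t\cdot(N_\lambda)=((1+t\phi)N_\lambda)$ defines an action of $\bG_a$ on $Y$, and $Y^{\bG_a}=X_{\Sigma\cup\{\phi\}}$.
\end{lm}

\begin{proof}
Let $N\in Y(R)$ and $t\in R$. The operator $g_t=1+t\phi$ is a graded $R$-linear automorphism of $F\otimes R$ with inverse $\sum_m(-t\phi)^m$; the sum is finite in each degree. Hence the graded $R$-modules $g_tN_\lambda$ satisfy the required rank and inclusion conditions. For $u\in\Sigma\cup\{x_0,\dots,x_n\}$ we have
$$g_t^{-1}u\,g_t=u+t\,g_t^{-1}[u,\phi].$$
By (ii) the right-hand side preserves $N_\lambda$. Therefore $u$ preserves $g_tN_\lambda$, that is, $g_tN\in Y(R)$. Next, for $s,t\in R$,
$$g_{s+t}^{-1}\,g_s\,g_t=1+st\,g_{s+t}^{-1}\phi^2$$
preserves $N_\lambda$ by (i). Thus $g_sg_tN_\lambda\subset g_{s+t}N_\lambda$. In each degree the two sides are direct summands of the same rank, so they are equal, and we have an action. Finally, $(1+t\phi)N_\lambda[t]=N_\lambda[t]$ in $F\otimes R[t]$ if and only if $\phi N_\lambda\subset N_\lambda$.
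\end{proof}

\subsection{Some algebras of differential operators.}\label{s.diff}
For $a\in\bN^{n+1}$ let $\partial^{[a]}=\prod_j\partial_j^{[a_j]}$ be the divided power derivative,
$$\partial^{[a]}(x^b)=\prod_j\binom{b_j}{a_j}\,x^{b-a}.$$
The operators $x^b\partial^{[a]}$ form a basis of the ring $\cD$ of differential operators on $S$. If $\epsilon_j$ denotes the $j$-th unit vector, then
\begin{equation}\label{comm}
[\partial^{[a]},x_j]=\partial^{[a-\epsilon_j]},
\end{equation}
where the right-hand side is $0$ if $a_j=0$. For $0\leq i\leq n-1$, let $\cD_i\subset\cD$ be the span of the $x^b\partial^{[a]}$ with $a_0=\dots=a_i=0$. This is the subring of $k[x_0,\dots,x_i]$-linear differential operators. In particular, $x_i$ is central in $\cD_i$, and $\cD_0\supset\cD_1\supset\cdots$.

We let $\cD$ act on $F$ by $u(fe_\alpha)=u(f)e_\alpha$. Let $E_{\alpha\beta}$ be the $S$-linear map which takes $e_\beta$ to $e_\alpha$ and kills the other basis vectors. It commutes with $\cD$ and has degree $\deg e_\alpha-\deg e_\beta$.

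Let $-1\leq i\leq n-1$ and $s\geq1$. An {\it elementary operator of level $(i,s)$} is an operator of the form
$$
\begin{array}{lll}
E_{\alpha\beta}\,x^b\partial^{[a]}, & \beta-\alpha\geq s, & \text{if } i=-1,\\[3pt]
x^b\partial^{[a]}, & a_0=\dots=a_i=0,\ \ b_i\geq s, & \text{if } i\geq0.
\end{array}
$$
It is homogeneous, and we call $|a|=\sum a_j$ its {\it order}. Put $J_{-2}=0$ and define inductively $K_{i,s}$ to be the linear span of $J_{i-1}$ and of the elementary operators of level $(i,s)$, and $J_i=K_{i,1}$. Thus $J_{-1}$ consists of the strictly upper triangular matrices over $\cD$ and, for $i\geq0$,
$$K_{i,s}=J_{i-1}+x_i^s\cD_i,\qquad J_i=J_{-1}+x_0\cD_0+\dots+x_i\cD_i.$$
These are graded spaces of operators, and $K_{i,s+1}\subset K_{i,s}$. For a graded space $K$ we write $K^+$ for the set of its homogeneous elements of degree $\geq0$.

\begin{lm}\label{lm.alg}
\begin{enumerate}[(a)]
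\item For $i\geq0$ we have $\cD_iJ_{i-1}\subset J_{i-1}$ and $J_{i-1}\cD_i\subset J_{i-1}$.
\item $K_{i,s}K_{i,s'}\subset K_{i,s+s'}$.
\item Let $u$ be an elementary operator of level $(i,s)$ and of degree $\geq0$. Then $u=x^cv$, where either $v$ is an elementary operator of degree $0$ with the same level and order as $u$, or $i\geq0$ and $v=\prod_{j>i}x_i^{a_j}\partial_j^{[a_j]}$.
\end{enumerate}
\end{lm}

\begin{proof}
The space $J_{-1}$ is a $\cD$-bimodule and, for $l<i$, $x_l\cD_l$ is a two-sided ideal in the ring $\cD_l\supset\cD_i$. This gives (a). Part (b) is clear for $i=-1$. For $i\geq0$ it follows from (a), from the centrality of $x_i$ in $\cD_i$, and from the inclusion $J_{i-1}J_{i-1}\subset J_{i-1}$, which holds by induction on $i$.

Let $\delta\geq0$ be the degree of $u$. If $u=E_{\alpha\beta}x^b\partial^{[a]}$, then
$$|b|=\delta+|a|+\deg e_\beta-\deg e_\alpha\geq\delta,$$
and we take for $x^c$ any divisor of $x^b$ of degree $\delta$. Let $i\geq0$ and $u=x^b\partial^{[a]}$, so that $|b|\geq|a|$. If $|a|\geq s$, then $x^b$ has a divisor $x^{b'}$ of degree $|a|$ which is divisible by $x_i^s$, and we take $v=x^{b'}\partial^{[a]}$. If $|a|<s$, then $x_i^{|a|}$ divides $x^b$, and we take $v=x_i^{|a|}\partial^{[a]}$.
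\end{proof}

We order the monomials of $F_d$ lexicographically: $x^ue_\alpha>x^ve_\beta$ if $\alpha<\beta$, or if $\alpha=\beta$ and the first nonzero entry of $u-v$ is positive. A subspace of $F_d$ of dimension $m$ is called {\it lexicographic} if it is spanned by the $m$ largest monomials.

\begin{lm}\label{lm.lex}
A subspace $V\subset F_d$ which is stable under all elements of $J_{n-1}$ of degree $0$ is lexicographic.
\end{lm}

\begin{proof}
For $0\neq f\in V$ let $\nu(f)$ be the smallest monomial occurring in $f$. The set $M$ of all $\nu(f)$ has $\dim V$ elements. It suffices to show that every monomial which is larger than an element of $M$ lies in $M$. Indeed, $M$ is then the set of the $\dim V$ largest monomials and $V$ is contained in its span.

Let $\nu(f)=x^ve_\beta<x^ue_\alpha$. If $\alpha<\beta$, the operator $E_{\alpha\beta}x^u\partial^{[v]}\in J_{-1}$ takes $x^ve_\beta$ to $x^ue_\alpha$ and kills all other monomials of $F_d$. Hence $x^ue_\alpha\in V$. If $\alpha=\beta$, let $i$ be the first index with $u_i\neq v_i$. Then $u_i>v_i$, and $i\leq n-1$ because $|u|=|v|$. The operator
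$$\psi=x_i^{u_i-v_i}\prod_{j>i}x_j^{u_j}\partial_j^{[v_j]}\in x_i\cD_i$$
has degree $0$. It takes every monomial $x^we_\gamma$ to $0$ or to a multiple of $x^{w+u-v}e_\gamma$, and it takes $x^ve_\alpha$ to $x^ue_\alpha$. Translation of exponents respects the order, so $\nu(\psi f)=x^ue_\alpha$.
\end{proof}

\subsection{Shrinking to the lexicographic point.}\label{s.chain}

\begin{Th}\label{th.chain}
Let $X$ be a nonempty graded Quot scheme over a field $k$. Then there is a point $\ell\in X(k)$ all of whose subspaces $(N_\lambda)_d$ are lexicographic, and $X$ shrinks to a closed subscheme whose only point is $\ell$.
\end{Th}

\begin{proof}
We first show that $X_{J_{i-1}^+}$ shrinks to $X_{J_i^+}$ for every $-1\leq i\leq n-1$. Fix $i$ and write $K_s=K_{i,s}$. Let $T$ be empty if $i=-1$, and let
$$T=\{x_i^m\partial_j^{[m]}\ :\ j>i,\ m\geq1\}\subset K_1^+$$
if $i\geq0$.

{\it Step 1: $X_{J_{i-1}^+}$ shrinks to $X_{J_{i-1}^+\cup T}$.} We may assume that $i\geq0$. For $j=i+1,\dots,n$ in turn, let $\Sigma$ consist of $J_{i-1}^+$ and of the operators $x_i^m\partial_{l}^{[m]}$ with $i<l<j$. Consider the substitution $x_j\mapsto x_j+tx_i$. It acts on $F$ by the one-parameter group
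$$g_t=\sum_{m\geq0}t^m\,x_i^m\partial_j^{[m]}.$$
This group carries submodules to submodules and commutes with the operators $x_i^m\partial_l^{[m]}$, $l>i$. If $u\in J_{i-1}^+$, then the coefficients of the powers of $t$ in $g_{-t}ug_t$ lie in $J_{i-1}^+$ by Lemma \ref{lm.alg} (a). Hence $g_t$ defines an action of $\bG_a$ on $X_\Sigma$. Its fixed subscheme is the locus where the $N_\lambda$ are also stable under all the operators $x_i^m\partial_j^{[m]}$. This proves the claim.

Put $Y_s=X_{K_s^+\cup T}$. Then $Y_1=X_{J_i^+}$. For $s\gg0$ we have $Y_s=X_{J_{i-1}^+\cup T}$: if $i=-1$ then $K_s=0$, and if $i\geq0$ then $x_i^s\cD_i$ maps $F$ into $F_{>d_1}$. So it remains to carry out the following step.

{\it Step 2: $Y_{s+1}$ shrinks to $Y_s$ for every $s\geq1$.} There are finitely many elementary operators of level $(i,s)$, of degree $0$ and of a given order. List all the elementary operators of this level and degree as $\phi_1,\phi_2,\dots$ so that the order does not decrease, and put
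$$\Sigma_l=K_{s+1}^+\cup T\cup\{\phi_1,\dots,\phi_l\}\subset K_1^+.$$
Then $X_{\Sigma_0}=Y_{s+1}$. If the order of $\phi_l$ exceeds $d_1-\deg e_1$, then $\phi_l$ kills $F_{\leq d_1}$, and so it lies in $A(X)$. By Lemma \ref{lm.alg} (c), the algebra generated by $S$ and by all the $\Sigma_l$ contains $K_s^+$. It follows that $X_{\Sigma_l}=Y_s$ for $l\gg0$.

It is therefore enough to check the hypotheses of Lemma \ref{lm.act} for $\Sigma=\Sigma_{l-1}$, $Y=X_\Sigma$ and $\phi=\phi_l$. The operator $\phi$ is nilpotent on each $F_d$, because either $\phi^2=0$ or $\phi^mF\subset x_i^mF$ for all $m$. Since $\phi\in K_s$ and $\Sigma\subset K_1^+$, Lemma \ref{lm.alg} (b) shows that the operators
$$\phi^m\quad(m\geq2),\qquad \phi^m[u,\phi]\quad(m\geq0,\ u\in\Sigma)$$
lie in $K_{s+1}^+\subset A(Y)$. It remains to treat $u=x_j$. By (\ref{comm}), the commutator $[\phi,x_j]$ is either $0$ or an elementary operator of level $(i,s)$ and of degree $1$ whose order is smaller than that of $\phi$. In particular it lies in $K_s$, whence $\phi^m[\phi,x_j]\in K_{s+1}^+$ for $m\geq1$. Finally, by Lemma \ref{lm.alg} (c), a nonzero $[\phi,x_j]$ equals $x^cv$, where $v$ is one of $\phi_1,\dots,\phi_{l-1}$ or a (possibly empty) product of elements of $T$. Thus $[\phi,x_j]\in A(Y)$. This completes Step 2.

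Since $X_{J_{-2}^+}=X$, we have shown that $X$ shrinks to $Z=X_{J_{n-1}^+}$. By Borel's fixed point theorem, an action of $\bG_a$ on a nonempty projective scheme has a fixed point over an algebraic closure $\overline k$. Hence $Z(\overline k)$ is nonempty. By Lemma \ref{lm.lex}, applied over $\overline k$, all the subspaces $(N_\lambda)_d$ of a point of $Z(\overline k)$ are lexicographic. Their dimensions are prescribed, so this point is unique and is defined over $k$.
\end{proof}

\begin{rem}
Here is the simplest action which is not induced by a linear substitution. The ideal $(x,y)^2\subset k[x,y,z]$ is Borel-fixed but not lexicographic. The first operator in our list that does not preserve it is $\phi=xz\,\partial_y^{[2]}$. Its orbit consists of the ideals $(x^2,xy,y^2+t\,xz)$, and the limit as $t\to\infty$ is the lexicographic ideal $(x^2,xy,xz,y^3)$.
\end{rem}

\begin{rem}
The existence of $\ell$ is Macaulay's theorem (\cite{mac}) if $F=S$, and its extension by Hulett (\cite{hu}) for general $F$. These results were not used in the proof.
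\end{rem}

\section{Berkovich spaces.}\label{s.berk}

In this section $k$ is complete with respect to a non-archimedean, possibly trivial, absolute value.

\subsection{The homotopy attached to an action.}\label{s.flow}
Let $Y$ be a projective $k$-scheme with an action $\mu:\bA^1\times Y\to Y$ of $\bG_a$, and let $Z=Y^{\bG_a}$. The space $Y^{\an}$ is compact and Hausdorff, and $Z^{\an}$ is closed in it. The following construction is a special case of Berkovich's (\cite{b1}, \S\S 5.2, 6.1).

For $y\in Y^{\an}$ and a real number $\rho\geq0$, let $\sigma_\rho(y)\in(\bA^1\times Y)^{\an}$ be the Gauss point of radius $\rho$ over $y$. Over an affine open subset of $Y$ whose analytification contains $y$ it is the seminorm
\begin{equation}\label{gauss}
\sum_m f_mt^m\ \mapsto\ \max_m|f_m(y)|\,\rho^m.
\end{equation}
This formula shows that $\sigma_\rho(y)$ is continuous in $(y,\rho)$. It makes sense for any $k$-scheme of finite type in place of $Y$, and is compatible with morphisms of such schemes. We put
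$$\Phi_\rho=\mu^{\an}\circ\sigma_\rho:Y^{\an}\to Y^{\an}.$$
Then $\Phi_0$ is the identity, so every $\Phi_\rho$ is homotopic to the identity. Also, $\Phi_\rho$ fixes $Z^{\an}$ pointwise.

\begin{lm}\label{lm.flow}
Every open neighborhood of $Z^{\an}$ in $Y^{\an}$ contains $\Phi_\rho(Y^{\an})$ for all sufficiently large $\rho$.
\end{lm}

\begin{proof}
The Gauss norm of radii $(\rho,\rho')$ of a polynomial $\sum c_m(t+t')^m$ is equal to $\max_m|c_m|\max(\rho,\rho')^m$. Together with the associativity of the action this gives
$$\Phi_\rho\circ\Phi_{\rho'}=\Phi_{\max(\rho,\rho')}.$$
Hence the compact sets $\Phi_\rho(Y^{\an})$ decrease as $\rho$ grows, and a point $y$ of their intersection satisfies $\Phi_\rho(y)=y$ for all $\rho$. By compactness it suffices to prove that such a point lies in $Z^{\an}$.

Let $L=\cH(y)$ be the completed residue field and $y_L\in Y(L)$ the corresponding point. As $Y$ is proper, the orbit map $t\mapsto t\cdot y_L$ extends to a morphism $o:\bP^1_L\to Y_L$. It is $\bG_a$-equivariant, because it is so on the dense open subset $\bA^1_L$. Therefore $o(\infty)\in Z(L)$. Now $\Phi_\rho(y)$ is the image of the Gauss point of radius $\rho$ under the continuous map
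$$(\bP^1_L)^{\an}\to Y_L^{\an}\to Y^{\an},$$
and these Gauss points converge to $\infty$ as $\rho\to\infty$. So $y=\lim\Phi_\rho(y)$ is the image of $o(\infty)$, which lies in $Z^{\an}$.
\end{proof}

We write $[\,\cdot\,,\cdot\,]$ below for the set of homotopy classes of continuous maps.

\begin{pr}\label{pr.shape}
For every finite simplicial complex $\Pi$, the restriction map $[Y^{\an},\Pi]\to[Z^{\an},\Pi]$ is a bijection.
\end{pr}

\begin{proof}
The space $\Pi$ is a retract of an open subset of a Euclidean space. By the Tietze theorem, a map to $\Pi$ from a closed subset of a compact Hausdorff space extends to a neighborhood of this subset.

Let $f:Z^{\an}\to\Pi$ be a map and $\tilde f$ an extension to a neighborhood. By Lemma \ref{lm.flow}, for large $\rho$ the composition $\tilde f\circ\Phi_\rho$ is defined on all of $Y^{\an}$, and it restricts to $f$. This proves surjectivity.

Let $f,g:Y^{\an}\to\Pi$ have homotopic restrictions. Together with a homotopy, they define a map to $\Pi$ from
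$$(Y^{\an}\times\{0,1\})\cup(Z^{\an}\times[0,1])\subset Y^{\an}\times[0,1].$$
Extend it to a neighborhood. This neighborhood contains $U\times[0,1]$ for some open $U\supset Z^{\an}$, and hence contains $\Phi_\rho(Y^{\an})\times[0,1]$ for large $\rho$. Thus $f\circ\Phi_\rho$ is homotopic to $g\circ\Phi_\rho$, and so $f$ is homotopic to $g$.
\end{proof}

\subsection{Contractibility.}\label{s.contr}

\begin{Th}\label{th.contr}
Let $X$ be a nonempty graded Quot scheme over $k$; for example, a nonempty Hilbert scheme or nested Hilbert scheme of $\bP^n_k$. Then $X^{\an}$ is contractible.
\end{Th}

\begin{proof}
By a theorem of Hrushovski and Loeser (\cite{hl}, Th. 14.2.1), the Berkovich space of a quasi-projective variety over $k$ admits a strong deformation retraction onto a subspace homeomorphic to a finite simplicial complex. As $X$ and $X_{\red}$ have the same Berkovich space, there is a homotopy equivalence $f:X^{\an}\to\Pi$ with $\Pi$ a finite simplicial complex. Apply Proposition \ref{pr.shape} to each step of the chain given by Theorem \ref{th.chain}. The Berkovich space of its last term is the point $\ell$, so the restriction map
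$$[X^{\an},\Pi]\to[\{\ell\},\Pi]$$
is a bijection. Hence $f$ is homotopic to the constant map with value $f(\ell)$. Composing with a homotopy inverse of $f$, we see that the identity of $X^{\an}$ is homotopic to a constant map.
\end{proof}

\section{The weight complex.}\label{s.wc}

In this section $k$ is algebraically closed and $X$ is a nonempty graded Quot scheme over $k$. A {\it variety} is a reduced separated $k$-scheme of finite type.

\subsection{A stratification by cylinders.}\label{s.cyl}

\begin{pr}\label{pr.cyl}
There are closed subvarieties $X_{\red}=V_0\supset V_1\supset\dots\supset V_e=\{\ell\}$ such that each $V_j\setminus V_{j+1}$ is isomorphic to $\bA^1\times B_j$ for some variety $B_j$.
\end{pr}

\begin{proof}
We use the following form of Rosenlicht's theorem (\cite{ro}; \cite{po}, Th. 1). If a connected solvable affine group acts on an irreducible variety, then some dense invariant open subset is isomorphic to $\bA^a\times\bG_m^b\times B$ in such a way that the orbits are the fibers of the projection to $B$. For an action of $\bG_a$ without fixed points, the orbits are curves dominated by $\bA^1$, so that $a=1$ and $b=0$.

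Let $\bG_a$ act on a projective scheme $Y$, let $Z=Y^{\bG_a}$, and let $V\subset Y_{\red}$ be an invariant closed subvariety which strictly contains $Z_{\red}$. The irreducible components of $V$ are invariant. Therefore $V\setminus Z$ contains a nonempty irreducible invariant open subset and, by the above, a nonempty invariant open subset of the form $\bA^1\times B$. Remove it from $V$ and repeat. By noetherian induction we pass from $Y_{\red}$ to $Z_{\red}$ in finitely many steps. It remains to apply this to each step of the chain in Theorem \ref{th.chain}.
\end{proof}

\subsection{Divisibility by the Lefschetz motive.}\label{s.div}
Assume that $k$ has characteristic $0$. Let $\Chow$ be the category of contravariant effective Chow motives over $k$ with integral coefficients, and write $M(\bP^1)=\one\oplus\bL$. Gillet and Soul\'e (\cite{gs}, Th. 2) assign to every variety $V$ an object $W(V)$ of the bounded homotopy category $K^b(\Chow)$ with the following properties.
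\begin{enumerate}[(i)]
\item $W$ is contravariant for proper morphisms, and $W(V)=M(V)$ if $V$ is smooth and projective.
\item For a closed subvariety $V'\subset V$ there is a distinguished triangle
$$W(V\setminus V')\to W(V)\to W(V')\to W(V\setminus V')[1].$$
\item $W(V\times V')\simeq W(V)\otimes W(V')$.
\end{enumerate}
We put $W(X)=W(X_{\red})$.

\begin{Th}\label{th.weight}
There is a complex $C\in K^b(\Chow)$ such that $W(X)\simeq\one\oplus(\bL\otimes C)$.
\end{Th}

\begin{proof}
The functor $\bL\otimes-$ is fully faithful on $\Chow$, and hence on $K^b(\Chow)$. Its essential image $\cM$ is therefore a triangulated subcategory. By (i) and (ii) we have $W(\bA^1)\simeq\bL$, so $W(\bA^1\times B)\in\cM$ for every $B$ by (iii). Proposition \ref{pr.cyl} and (ii) now give $W(X_{\red}\setminus\{\ell\})\in\cM$. Finally, the triangle (ii) for $\{\ell\}\subset X_{\red}$ splits, because the proper morphism $X_{\red}\to\{\ell\}$ is a retraction.
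\end{proof}

\begin{rem}
Let $\Gamma$ be an additive functor from $\Chow$ to abelian groups which vanishes on all motives of the form $\bL\otimes M$. Examples are given by $H^0(-,\Omega^j)$, by $H^j(-,\cO)$ and by the Brauer group. The complex $W(X)$ is represented by the motives of the terms of any smooth projective hyperenvelope $\widetilde X_\bullet\to X_{\red}$ (\cite{gs}, \S 2). So Theorem \ref{th.weight} implies that the sequence
$$0\to\Gamma(\one)\to\Gamma(M(\widetilde X_0))\to\Gamma(M(\widetilde X_1))\to\cdots$$
is exact. This is a global cancellation, since resolutions of individual components of a Hilbert scheme can carry nonzero holomorphic forms of positive degree (\cite{hm}).
\end{rem}

\subsection{Cohomology.}\label{s.coh}
For a projective variety $V$ over $\bC$ and a commutative ring $A$, the {\it weight filtration} $W_\cdot$ on $H^*(V(\bC),A)$ is the filtration defined by a spectral sequence
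\begin{equation}\label{wss}
E_2^{ij}=H^i\big(H^j(W(V),A)\big)\Longrightarrow H^{i+j}(V(\bC),A),
\end{equation}
so that $\Gr^W_jH^{i+j}=E_\infty^{ij}$ (\cite{gs}, \S 3.1). Here $H^j(-,A)$ is applied to each term of $W(V)$. For $A=\bQ$ this is Deligne's weight filtration.

\begin{Th}\label{th.coh}
Let $m>0$.
\begin{enumerate}[(a)]
\item If $k=\bC$, then $W_1H^m(X(\bC),A)=0$ for every commutative ring $A$.
\item If $k=\bC$, then $\Gr^0_FH^m(X(\bC),\bC)=0$, where $F^\cdot$ is the Hodge filtration. Equivalently, the $m$-th hypercohomology of the Du Bois complex $\underline\Omega^0_X$ vanishes.
\item If $k$ has characteristic $p>0$, then $H^m_{\et}(X,\bZ/p)=0$, and the Frobenius acts nilpotently on $H^m(X,\cO_X)$.
\end{enumerate}
\end{Th}

\begin{proof}
For an effective motive $M$ and $j\leq1$ we have $H^j(\bL\otimes M,A)=H^{j-2}(M,A)=0$. By Theorem \ref{th.weight}, the only term of (\ref{wss}) for $X_{\red}$ with $j\leq1$ which can be nonzero is $E_2^{00}$. This proves (a).

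The mixed Hodge structure $H^*_c(\bA^1\times B)=H_c^{*-2}(B)(-1)$ has $\Gr^0_F=0$. The functor $\Gr_F^0$ is exact on mixed Hodge structures, so the long exact sequences of the pairs $(V_j,V_{j+1})$ of Proposition \ref{pr.cyl} show that $X$ and $\ell$ have the same $\Gr_F^0H^*$. The second formulation in (b) follows from Du Bois' isomorphism $\mathbb H^m(X,\underline\Omega^0_X)\simeq\Gr^0_FH^m(X(\bC),\bC)$ for proper $X$ (\cite{db}).

Over an algebraically closed field of characteristic $p$, the Artin--Schreier sequence shows that $\bP^1$ has the $\bZ/p$-cohomology of a point, that is, $H^*_c(\bA^1,\bZ/p)=0$. By proper base change, $H^*_c(\bA^1\times B,\bZ/p)=0$ for every $B$. The first assertion of (c) now follows from Proposition \ref{pr.cyl} as above. For a proper $k$-scheme $X$, the space $H^m(X,\cO_X)$ is the direct sum of a subspace on which the Frobenius is nilpotent and of $H^m_{\et}(X,\bZ/p)\otimes k$ (\cite{sga}, \S 2). This gives the second assertion.
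\end{proof}

\begin{rem}
The bound on weights in (a) is sharp, and so is the power of $\bL$ in Theorem \ref{th.weight}: if $\dim X>0$, the class of an ample line bundle is nonzero in $\Gr^W_2H^2(X(\bC),\bQ)$. We do not know whether the groups $H^m(X,\cO_X)$, $m>0$, themselves vanish. This cannot be a formal consequence of Theorem \ref{th.chain}. Indeed, a cuspidal cubic curve shrinks to a subscheme supported at its cusp, and it has $H^1(\cO)\neq0$.
\end{rem}

\begin{thebibliography}{dFKX}

\bibitem[B1]{b1} V. Berkovich, {\it Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[B2]{b2} V. Berkovich, {\it An analog of Tate's conjecture over local and finitely generated fields}, Int. Math. Res. Not. 2000, no. 13, 665--680.

\bibitem[Bo]{bo} M. Bondarko, {\it Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory 6 (2010), 387--504.

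\bibitem[BF]{bf} M. Brown, T. Foster, {\it Rational connectivity and analytic contractibility}, J. Reine Angew. Math. 747 (2019), 45--62.

\bibitem[CK]{ck} I. Ciocan-Fontanine, M. Kapranov, {\it Derived Quot schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) 34 (2001), 403--440.

\bibitem[dFKX]{dfkx} T. de Fernex, J. Koll\'ar, C. Xu, {\it The dual complex of singularities}, Adv. Stud. Pure Math. 74 (2017), 103--129.

\bibitem[DB]{db} P. Du Bois, {\it Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere}, Bull. Soc. Math. France 109 (1981), 41--81.

\bibitem[F]{f} J. Fogarty, {\it Algebraic families on an algebraic surface}, Amer. J. Math. 90 (1968), 511--521.

\bibitem[GS]{gs} H. Gillet, C. Soul\'e, {\it Descent, motives and $K$-theory}, J. Reine Angew. Math. 478 (1996), 127--176.

\bibitem[G]{g} G. Gotzmann, {\it Eine Bedingung f\"ur die Flachheit und das Hilbertpolynom eines graduierten Ringes}, Math. Z. 158 (1978), 61--70.

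\bibitem[HS]{hs} M. Haiman, B. Sturmfels, {\it Multigraded Hilbert schemes}, J. Algebraic Geom. 13 (2004), 725--769.

\bibitem[HM]{hm} J. Harris, D. Mumford, {\it On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982), 23--88.

\bibitem[H]{h} R. Hartshorne, {\it Connectedness of the Hilbert scheme}, Publ. Math. IH\'ES 29 (1966), 5--48.

\bibitem[Ho]{ho} G. Horrocks, {\it Fixed point schemes of additive group actions}, Topology 8 (1969), 233--242.

\bibitem[HL]{hl} E. Hrushovski, F. Loeser, {\it Non-archimedean tame topology and stably dominated types}, Ann. of Math. Stud. 192, Princeton Univ. Press, 2016.

\bibitem[Hu]{hu} H. Hulett, {\it A generalization of Macaulay's theorem}, Comm. Algebra 23 (1995), 1249--1263.

\bibitem[K]{sga} N. Katz, {\it Une formule de congruence pour la fonction $\zeta$}, SGA 7 II, Expos\'e XXII, Lecture Notes in Math. 340, Springer, 1973.

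\bibitem[Mac]{mac} F. S. Macaulay, {\it Some properties of enumeration in the theory of modular systems}, Proc. London Math. Soc. 26 (1927), 531--555.

\bibitem[M]{m} D. Mall, {\it Connectedness of Hilbert function strata and other connectedness results}, J. Pure Appl. Algebra 150 (2000), 175--205.

\bibitem[Pa]{pa} K. Pardue, {\it Deformation classes of graded modules and maximal Betti numbers}, Illinois J. Math. 40 (1996), 564--585.

\bibitem[PS]{ps} I. Peeva, M. Stillman, {\it Connectedness of Hilbert schemes}, J. Algebraic Geom. 14 (2005), 193--211.

\bibitem[Po]{po} V. L. Popov, {\it Birational splitting and algebraic group actions}, Eur. J. Math. 2 (2016), 283--290.

\bibitem[Re]{re} A. Reeves, {\it The radius of the Hilbert scheme}, J. Algebraic Geom. 4 (1995), 639--657.

\bibitem[Ro]{ro} M. Rosenlicht, {\it Some basic theorems on algebraic groups}, Amer. J. Math. 78 (1956), 401--443.

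\bibitem[V]{v} R. Vakil, {\it Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006), 569--590.

\end{thebibliography}

\end{document}
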